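\documentclass[3p]{elsarticle}
\usepackage{amssymb,amsmath,amsthm,esint,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\BBR{{\mathbb R}}
\def\BB{{\mathbb B}}
\def\cR{{\mathcal R}}
\def\eps{\varepsilon}
\def\hd{\hat\delta}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\begin{frontmatter}
\title{Carleson measure well-posedness for the Ricci--DeTurck flow\\ with $BMO$ initial metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We consider the Ricci--DeTurck flow on closed manifolds and on $\BBR^n$ with initial metrics that are only measurable. Our main result is that small mean oscillation suffices for the existence and uniqueness of a smooth solution. The initial metric need not be close to a continuous one, need not have weak derivatives, and need not be bounded above or below by a smooth metric. This is the $BMO$ endpoint of the existence theorems of Simon, Koch--Lamm, Lamm--Simon and Chu--Lee. On closed manifolds we identify the class of data exactly: an affine invariant $BMO$ condition characterizes the initial traces of the solutions whose gradient satisfies a small Carleson measure bound. As an application, lower bounds for the scalar curvature pass to limits in measure of metrics with uniformly small mean oscillation.
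\end{abstract}
\end{frontmatter}

\tableofcontents

\section{Introduction}

\subsection{Setup and main result}
Let $(M,h)$ be a closed connected Riemannian manifold of dimension $n\ge2$, or $\BBR^n$ with its Euclidean metric. We write $D$ for the Levi-Civita connection of $h$ and take all integrals and averages with respect to the volume measure of $h$. The Ricci--DeTurck flow is the system
\begin{equation}\label{eq:flow}
\partial_t g=-2\Ric(g)+\mathcal L_Xg,\qquad X^k=g^{ij}\big(\Gamma(g)^k_{ij}-\Gamma(h)^k_{ij}\big).
\end{equation}
Pulling back by the flow of $-X$ turns it into the Ricci flow. A \emph{solution} on $(0,T]$ is a smooth family of Riemannian metrics satisfying \eqref{eq:flow}. A \emph{measurable metric} is a measurable symmetric $2$-tensor that is positive definite almost everywhere. Two metrics are compared pointwise by
\[
\delta(g,g')=\min\{a\ge0\mid e^{-a}g'\le g\le e^ag'\},\qquad \hd=\min\{\delta,1\}.
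\]
We call a measurable metric $g_0$ the \emph{trace} of $g$ if $\delta(g(t),g_0)\to0$ locally in measure as $t\to0$.

\begin{definition}
A solution $g$ on $(0,T]$ is an $\eps$-Carleson solution if, for all $t\le T$ and $x\in M$,
\[
\sqrt t\,|Dg|_g+t\,|\partial_tg|_g\le\eps\qquad\text{and}\qquad
\int_0^t\fint_{B_{g(t)}(x,\sqrt t)}|Dg(s)|^2_{g(s)}\,dy\,ds\le\eps^2 .
\]
\end{definition}

By well-posedness for a class of measurable metrics we mean three things.
\begin{enumerate}[label=\upshape(\roman*)]
\item Every small Carleson solution has a trace in the class.
\item Every small element of the class is the trace of exactly one small Carleson solution.
\item The size of the solution is comparable to the size of its trace.
\end{enumerate}
The class for which this holds is described in Section \ref{sec:introgauge}. We first state a consequence that involves only the usual mean oscillation
\[
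[f]_r=\sup_{x\in M,\ \rho\le r}\ \inf_{c}\Big(\fint_{B_h(x,\rho)}|f-c|^2\Big)^{1/2}.
\]
Here tensors are regarded as matrix-valued functions by means of a fixed isometric embedding of $M$, which for $\BBR^n$ is the identity.

\begin{theorem}\label{thm:main}
For $K\ge1$ there are $\beta_0,C>0$, depending only on $n$ and $K$, such that the following holds for $0<\beta\le\beta_0$. Let $g_0=e^{2u}\gamma$ with $u\in L^2_{loc}(M)$ and $K^{-1}h\le\gamma\le Kh$.
\begin{enumerate}[label=\upshape(\roman*)]
\item If $M=\BBR^n$ and $[u]_\infty+[\gamma]_\infty\le\beta$, then $g_0$ is the trace of a complete $C\beta$-Carleson solution on $(0,\infty)$.
\item If $M$ is closed and $[u]_r+[\gamma]_r\le\beta$ for some $r>0$, then $g_0$ is the trace of a $C\beta$-Carleson solution on $(0,T]$. The time $T>0$ depends only on $h,K,\beta,r$ and an upper bound for $\|u\|_{L^1}$.
\end{enumerate}
In both cases $|\Rm(g(t))|_{g(t)}\le C\beta/t$. Moreover, $g$ is the only $\eps_0$-Carleson solution with trace $g_0$, where $\eps_0=\eps_0(n)>0$.
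\end{theorem}

Part (ii) applies whenever $u$ and $\gamma$ belong to $VMO$, with no smallness assumption. It also applies to $\dist_h(\cdot,\Sigma)^{2a}h$ for a closed submanifold $\Sigma$ of positive codimension and small $|a|$. This metric is unbounded if $a<0$, and it gives length zero to all curves in $\Sigma$ if $a>0$.

\subsection{Previous results on the Ricci flow with rough initial data}
For smooth data, short time existence is due to Hamilton \cite{H82}, DeTurck \cite{D83} and Shi \cite{Sh89}. Simon \cite{Si02} started \eqref{eq:flow} from metrics that are close in $L^\infty$ to a smooth one, in particular from continuous metrics. Koch and Lamm \cite{KL12} proved global existence, uniqueness and analyticity for small $L^\infty$ perturbations of the Euclidean metric. Their solution space contains a Carleson norm and is modelled on the one of Koch and Tataru \cite{KT01}. Burkhardt-Guim \cite{BG19} developed this theory on closed manifolds.

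A second line of work replaces closeness in $L^\infty$ by critical Sobolev regularity. Lamm and Simon \cite{LS23} treated uniformly elliptic $W^{2,2}$ metrics in dimension four. Chu and Lee \cite{CL22} treated uniformly elliptic metrics in all dimensions under a scale invariant smallness condition on $Dg_0$, which covers $W^{1,n}$.

All these hypotheses imply that $g_0$ is uniformly elliptic and has small mean oscillation at small scales. It is natural to ask whether the last property alone is enough, and whether uniform ellipticity is needed. For the harmonic map flow, which is semilinear, Wang \cite{W11} passed from $L^\infty$ to $BMO$. For the Ricci flow the question has, to our knowledge, remained open, even for uniformly elliptic $VMO$ metrics. Theorem \ref{thm:main} answers it. Up to the value of the smallness constants, the case $u=0$ contains the existence statement of \cite{KL12} and those of \cite{Si02,LS23,CL22} on closed manifolds.

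Ricci flows from metrics that are not uniformly elliptic have been constructed under geometric hypotheses of a different kind. These include lower curvature bounds \cite{ST21}, conical asymptotics \cite{GS18}, and lower bounds for scalar curvature and entropy \cite{LNN23}. In dimension two, Topping and Yin \cite{TY21} allow arbitrary non-atomic Radon measures as conformal factors. The interest of our results therefore lies mainly in dimensions $n\ge3$.

\subsection{Ansatz}
The contraction argument of \cite{KL12} treats $g^{ab}D_aD_b$ as a small perturbation of one fixed Laplacian. This is impossible for $BMO$ data. We take our method instead from Zato\'n \cite{Z19}, who built on Auscher, Monniaux and Portal \cite{AMP19}.

It is shown in \cite{Z19} that, for every linear parabolic system with bounded measurable coefficients, a Carleson bound for the gradient of a solution is equivalent to $BMO$ regularity of its trace. The proof never compares the coefficients with constant ones. On each Carleson box one subtracts a conserved solution, which for second order systems is a constant, and applies energy estimates with the exponential weights of Davies \cite{Da95}. Traces are obtained by reading the energy identity backwards in time. For scalar quasilinear equations with bounded data, a related linear theory has recently been used by Auscher and Bechtel \cite{AB26}.

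We follow this scheme with slowly varying metrics in the role of the constants. Two difficulties are absent from the linear theory. The flow need not be uniformly parabolic on any Carleson box, and its quadratic term has the same size as the dissipation. We overcome both by truncating the energy, so that it only sees the region where $g$ is comparable to the reference metric. The truncated energy is coercive outside an exceptional set. A covering argument shows that this set carries only a fraction $O(\eps^2)$ of the Carleson norm, so that its contribution can be absorbed.

\subsection{The Carleson measure well-posedness}\label{sec:introgauge}
If a metric degenerates, its oscillation has to be measured on ellipsoids that depend on the metric itself. A similar situation occurs for the sections of the Monge--Amp\`ere equation \cite{CG96}.

\begin{definition}\label{def:gauge}
A family $(G_t)_{0<t\le T}$ of locally Lipschitz metrics is $\eps$-slow if
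\begin{equation}\label{eq:G1}
\delta(G_s,G_t)\le\eps|\log(t/s)|\qquad\text{and}\qquad\sqrt t\,|DG_t|_{G_t}\le\eps\quad\text{a.e.}
\end{equation}
Let $d_t$ be the distance of the metric $G_t/t$, let $B_t(x,L)$ be its open balls, and put $B_t(x)=B_t(x,1)$. An $\eps$-slow family is an $\eps$-gauge for a measurable metric $g_0$ if
\begin{equation}\label{eq:G2}
\fint_{B_t(x)}\hd(g_0,G_t)^2\le\eps^2\qquad\text{for all }t\le T,\ x\in M.
\end{equation}
\end{definition}

One should think of $G_t$ as the average of $g_0$ at its own scale $\sqrt t$. The gauge is determined by $g_0$ up to an error $C\eps$, see Lemma \ref{lem:gaugeunique}. The truncation in \eqref{eq:G2} is in the spirit of Str\"omberg \cite{St79}.

\begin{theorem}\label{thm:char}
There are $\eps_0,C>0$, depending only on $n$, such that the following holds on every closed manifold for $0<\eps\le\eps_0$.
\begin{enumerate}[label=\upshape(\roman*)]
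\item Every $\eps$-Carleson solution has a trace, and this trace has a $C\eps$-gauge.
\item If $g_0$ has an $\eps$-gauge $G$ on $(0,T]$, then $g_0$ is the trace of a $C\eps$-Carleson solution with $|\Rm|\le C\eps/t$. Its existence time depends only on $h,\eps,T$ and an upper bound for $\delta(G_T,h)$.
\item Two $\eps_0$-Carleson solutions with the same trace coincide on their common interval of existence.
\end{enumerate}
\end{theorem}

By (i), the class of data in (ii) cannot be enlarged without leaving the class of Carleson solutions. It contains the metrics of Theorem \ref{thm:main}, and also metrics of unbounded eccentricity, such as $h_N+e^{2u}dz^2$ on $N\times S^1$ with $u$ small in $BMO(N)$. Both claims are checked in the Appendix.

\subsection{Lower bounds for the scalar curvature}
Gromov \cite{G14} proved that lower bounds for the scalar curvature survive uniform convergence of metrics, and Bamler \cite{B16} gave a proof by Ricci flow. Chu and Lee \cite{CL22} obtained the same conclusion for uniformly elliptic sequences converging in $W^{1,n}$. Combining Bamler's strategy with our estimates gives the following result, in which the metrics need not converge uniformly, be uniformly elliptic, or obey any derivative bound.

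\begin{theorem}\label{thm:scal}
Let $M$ be closed. Let $g_0^j=e^{2u_j}\gamma_j$ be smooth metrics satisfying the hypotheses of Theorem \ref{thm:main}(ii) with the same $K,\beta,r$. Suppose that they converge in measure to a smooth metric $g_0$. If $\Scal(g_0^j)\ge k$ for a constant $k$ and all $j$, then $\Scal(g_0)\ge k$.
\end{theorem}

\subsection{Structure of the paper}
Section \ref{sec:review} collects classical facts and develops the geometry of gauges. The truncated energy inequality and the Carleson estimate are proved in Section \ref{sec:energy}, and traces are studied in Section \ref{sec:traces}. Section \ref{sec:existence} constructs solutions. Section \ref{sec:uniqueness} proves uniqueness and completes the proofs of Theorems \ref{thm:main} and \ref{thm:char}. Scalar curvature is the subject of Section \ref{sec:scal}. The Appendix constructs gauges from ordinary mean oscillation bounds.

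\subsection{Remarks}
We make no claim about data with large mean oscillation. Uniqueness refers to \eqref{eq:flow} with the fixed connection $D$, and not to all Ricci flows up to diffeomorphism. On $\BBR^n$ the trace and uniqueness theorems hold for arbitrary gauges, but we prove existence only for the data in Theorem \ref{thm:main}(i).

\section{Review}\label{sec:review}

\subsection{Notation}
Unless stated otherwise, $C$ depends only on $n$. The number $\eps>0$ is always below a threshold depending only on $n$, which we lower finitely many times. For a tensor $S$, all indices in $|S|_g$ are contracted with $g$. We write $\BB_r$ for the Euclidean ball of radius $r$ about the origin and $I$ for the Euclidean metric in a chart. The $r$-neighbourhood of $U\subseteq M$ with respect to $h$ is $U_r$.

The function $\delta$ is a complete distance on the positive definite forms, and its balls are convex. We put
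\[
\omega_U(g,g')=\|\hd(g,g')\|_{L^2(U)} .
\]
Local convergence in measure means convergence with respect to $\omega_U$ for every bounded $U$. For this convergence the measurable metrics are complete and the smooth metrics are dense.

\subsection{The equation and classical parabolic theory}\label{sec:classical}
Let $\cR$ be the curvature of $D$, viewed as a $(1,3)$-tensor. By \cite[Lemma 2.1]{Sh89}, system \eqref{eq:flow} has the form
\begin{equation}\label{eq:div}
\partial_tg=D_a(g^{ab}D_bg)+Q(g),\qquad Q(g)=g^{-1}*g^{-1}*Dg*Dg+g^{-1}*g*\cR .
\end{equation}
Here $*$ denotes a linear combination, with absolute coefficients, of contractions of upper with lower indices. In particular,
\begin{equation}\label{eq:Q}
|Q(g)|_g\le C\big(|Dg|_g^2+|\cR|_g\big),
\end{equation}
however far $g$ is from $h$. The system is invariant under $g(t)\mapsto\tau^{-1}g(\tau t)$.

We use the following classical facts \cite{LSU68,L96}.
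\begin{enumerate}[label=\upshape(P\arabic*)]
\item If $1<q<\infty$ and $f$ is smooth and compactly supported in $(-\infty,1]\times\BBR^n$, then $\|\partial_sf\|_q+\|\partial^2f\|_q\le C_q\|(\partial_s-\Delta)f\|_q$. For $q>n+2$ and a fixed support, the left side controls a parabolic H\"older norm of $\partial f$. We also use the interior Schauder estimates.
\item If $f\ge0$ satisfies $\partial_sf-a^{ab}\partial_a\partial_bf\le Cf$ on a cylinder, with $a$ uniformly elliptic and Lipschitz in space, then the value of $f$ at the centre of the top is at most a constant times its mean over the cylinder.
\item Call a smooth metric \emph{regular} if it is uniformly comparable to $h$ and all its $D$-derivatives are bounded. A regular metric is the initial value of a unique regular solution of the strictly parabolic system \eqref{eq:div} for a short time. This solution continues as long as these bounds persist.
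\end{enumerate}

\subsection{The geometry of slow families}
On $\BBR^n$ every $\eps$-slow family is called \emph{normalized}. On a closed manifold we require in addition that
\begin{equation}\label{eq:G0}
T\le c_h\eps^4\qquad\text{and}\qquad\delta(G_t,h)\le\tfrac14\log(1/t)\quad\text{for }t\le T,
\end{equation}
where $c_h\in(0,1]$ is fixed in the next proof. By \eqref{eq:G1}, every slow family becomes normalized on a shorter interval, whose length depends only on $h,\eps,T$ and an upper bound for $\delta(G_T,h)$. Normalization persists if $T$ is decreased or $\eps$ is increased.

\begin{lemma}\label{lem:geometry}
Let $G$ be a normalized $\eps$-slow family, $0<s\le t\le T$ and $x\in M$.
\begin{enumerate}[label=\upshape(\alph*)]
\item We have $d_s\ge d_t$. If $P$ is $D$-parallel transport along a curve from $y$ to $z$ of $d_t$-length $\ell$, then $\delta(P^*G_t(z),G_t(y))\le\eps\ell$. The metric $G_t$ is complete.
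\item There is a chart $\Psi\colon\BB_{10}\to M$ with $\Psi(0)=x$ in which $\hat G=t^{-1}\Psi^*G_t$ satisfies $\hat G(0)=I$ and $\delta(\hat G,I)\le C\eps$. The Christoffel symbols $\Gamma$ of $D$ in this chart satisfy $|\partial^j\Gamma|\le\eps^2$ for $j\le2$ and $|\partial^j\Gamma|\le C(j,h)$ for all $j$. The density of the volume measure varies by at most a factor $2$. Moreover,
\begin{equation}\label{eq:R}
t\,|\cR|_{G_t}\le\eps^2,\qquad\int_0^T\sup_M|\cR|_{G_\tau}\,d\tau\le\eps^2 .
\end{equation}
\item We have $|B_t(x,4)|\le C|B_t(x,1/4)|$. In particular, $B_t(x,2)$ is covered by $C$ balls $B_t(y)$, each of measure comparable to $|B_t(x)|$.
\item There is $\kappa=\kappa(n)$ such that the weight $\zeta_{t,x}=e^{-\kappa d_t(x,\cdot)}$ has the following property. If a Borel measure $\nu$ satisfies $\nu(B_s(y))\le A|B_s(y)|$ for all $y\in M$, then
\[
\int\zeta_{t,x}^2\,d\nu\le CA\,|B_t(x)| .
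\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By \eqref{eq:G1}, $G_s/s\ge(t/s)^{1-\eps}G_t/t$. For a parallel field $V$ along a curve $c$,
\[
\Big|\frac d{d\tau}\log G_t(V,V)\Big|\le|DG_t|_{G_t}|\dot c|_{G_t}\le\eps|\dot c|_{G_t/t}.
\]
For Lipschitz $G_t$ the integrated form of this inequality follows by mollification. Since $h$ is parallel, $\delta(G_t,h)$ is $\eps$-Lipschitz for $d_t$. Hence curves of finite $G_t$-length have finite $h$-length, which gives completeness.

(b) Let $A\colon\BBR^n\to T_xM$ be a linear isometry for the scalar product $G_t(x)/t$. Put $\Psi(y)=\exp_x(Ay)$, with the exponential map of $h$. On $\BBR^n$ this map is affine and $\Gamma$ and $\cR$ vanish.

On a closed manifold, \eqref{eq:G0} gives $|A|\le t^{3/8}$ and $|A^{-1}|\le t^{-5/8}$ with respect to $h$. The symbols $\Gamma^0$ of normal coordinates vanish at the origin, and $\Gamma(y)=A^{-1}\Gamma^0(Ay)(A\cdot,A\cdot)$. Therefore
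\[
|\partial^j\Gamma|\le C(j,h)|A^{-1}||A|^3\le C(j,h)\sqrt t\quad\text{on }\BB_{10},\qquad|\cR|_{G_t}\le C(h)t^{-1/2}.
\]
As $\sqrt T\le\sqrt{c_h}\,\eps^2$, a small $c_h$ makes $\Psi$ an embedding and gives the assertions about $\Gamma$, $\cR$ and the density.

In both cases $|D\hat G|_{\hat G}\le\eps$. Thus $|\partial\hat G|\le C\eps$ wherever $\delta(\hat G,I)\le1$, and integration along rays gives $\delta(\hat G,I)\le C\eps$.

(c) By (b), $\Psi(\BB_{L/2})\subseteq B_t(x,L)\subseteq\Psi(\BB_{2L})$ for $L\le4$. This gives the doubling inequality. The covering is obtained from a maximal $1$-separated subset.

(d) Let $L\ge1$ and take a maximal $1$-separated set $\{y_i\}$ in $B_t(x,L-\frac12)$. The balls $B_t(y_i,\frac12)$ are disjoint subsets of $B_t(x,L)$, and the balls $B_t(y_i,3)$ cover $B_t(x,L+1)$. Hence $|B_t(x,L+1)|\le C|B_t(x,L)|$. For large $\kappa$ it follows that $\int\zeta_{t,x}^2\le C|B_t(x)|$. By (a) and (c),
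\[
\zeta_{t,x}^2(z)\le C\int_{B_s(z)}\frac{\zeta_{t,x}^2(y)}{|B_s(y)|}\,dy .
\]
Integrate this against $\nu$ and apply Fubini's theorem.
\end{proof}

\subsection{Carleson measures}
For a Borel measure $\mu$ on $(0,T]\times M$ we set
\[
\|\mu\|_{\mathcal C}=\sup_{t\le T,\ x\in M}\frac{\mu\big((0,t]\times B_t(x)\big)}{|B_t(x)|}.
\]
Let $U^t=\{y\mid d_t(y,U)<1\}$. We say that a continuous metric $H$ is \emph{steady} on $(0,t]\times U$ if
\[
|\delta(G_s,H)(y)-\delta(G_s,H)(z)|\le2\eps\qquad\text{for }s\le t,\ y\in U,\ z\in B_s(y).
\]

\begin{lemma}\label{lem:steady}
Let $G$ be a normalized $\eps$-slow family.
\begin{enumerate}[label=\upshape(\roman*)]
\item The metric $G_t$ is steady on $(0,t]\times M$.
\item Let $H$ be uniformly continuous and comparable to $h$ on $U_1$, and let $\delta(G_T,h)\le\Lambda$ on $U$. There is $t_0>0$, depending only on $h,H,U,\eps,T,\Lambda$, such that $H$ is steady on $(0,t_0]\times U$ and $U^{t_0}\subseteq U_1$.
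\end{enumerate}
\end{lemma}

\begin{proof}
Join $y$ to $z$ by a curve of $d_s$-length less than $1$. By Lemma \ref{lem:geometry}(a), parallel transport along it changes each of $G_s$ and $G_t$ by at most $\eps$. This proves (i).

In (ii), we have $\delta(G_s,h)\le\Lambda+\eps\log(T/s)+\eps$ along the curve. Its $h$-length therefore tends to zero with $s$, uniformly in $y\in U$. For small $s$, parallel transport thus changes $H$ by at most $\eps$.
\end{proof}

The next lemma adapts the classical proof of Carleson's embedding theorem \cite[Chap.\ II, \S2]{St93}.

\begin{lemma}\label{lem:weak}
Let $G$ be a normalized $\eps$-gauge for $g_0$, let $H$ be steady on $(0,t]\times U$, and let $\lambda\ge10\eps$. Then
\[
\mu\{(s,y)\in(0,t]\times U\mid\delta(G_s,H)(y)>\lambda\}\le C\|\mu\|_{\mathcal C}\,\big|\{z\in U^t\mid\delta(g_0,H)(z)>\lambda/2\}\big|.
\]
\end{lemma}

\begin{proof}
Put $t_k=2^{-k}t$ and $Y_k=\{y\in U\mid\delta(G_{t_k},H)(y)>\lambda-\eps\}$. For $y\in Y_k$ we have $\delta(G_{t_k},H)>\lambda-3\eps$ on $B_{t_k}(y)$. By \eqref{eq:G2}, $\delta(g_0,G_{t_k})\le2\eps$ on three quarters of this ball. On that part, $\delta(g_0,H)>\lambda-5\eps\ge\lambda/2$.

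For $k=0,1,\dots$ in turn, select a maximal family of disjoint balls $B_{t_k}(y)$ with $y\in Y_k$ that avoid the balls already selected. Call all selected balls $B_{s_i}(y_i)$. They lie in $U^t$, so their total measure is at most $\frac43$ times the measure on the right side of the claim.

If $(s,y)$ belongs to the set on the left and $t_k/2<s\le t_k$, then $y\in Y_k$. Hence $B_{t_k}(y)$ meets some $B_{s_i}(y_i)$ with $s_i\ge t_k$. Since $d_{s_i}\le d_{t_k}$, we get $(s,y)\in(0,s_i]\times B_{s_i}(y_i,2)$. By Lemma \ref{lem:geometry}(c), the $\mu$-measure of this box is at most $C\|\mu\|_{\mathcal C}|B_{s_i}(y_i)|$. Now sum over $i$.
\end{proof}

Surface measure on the slice $\{t\}\times M$ has Carleson norm at most $1$. For this measure the lemma gives
\begin{equation}\label{eq:slice}
|\{y\in U\mid\delta(G_t,H)>\lambda\}|\le C\,|\{z\in U^t\mid\delta(g_0,H)>\lambda/2\}|.
\end{equation}

\begin{lemma}\label{lem:gaugeunique}
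Two normalized $\eps$-gauges $G,G'$ for $g_0$ on $(0,T]$ satisfy $\delta(G_t,G'_t)\le C\eps$ everywhere.
\end{lemma}

\begin{proof}
Suppose that $\delta(G_t,G_t')(x)\le\frac12$. Consider a curve from $x$ of $d_t$-length less than $\frac12$. As long as $G_t'\le4G_t$ along it, its $d_t'$-length is less than $1$, and $\delta(G_t,G_t')$ changes by at most $2\eps$. By continuity this remains true along the whole curve. Hence $B_t(x,\frac12)\subseteq B_t'(x)$, and likewise $B_t'(x,\frac12)\subseteq B_t(x)$. All these balls therefore have comparable measure. Averaging over $B_t(x,\frac12)$ and using \eqref{eq:G2} for both gauges, we obtain $\delta(G_t,G_t')(x)\le C\eps$.

So the continuous function $\delta(G_t,G_t')(x)$ on the connected set $(0,T]\times M$ omits the interval $(C\eps,\frac12]$. It remains to find one point where it is at most $\frac12$. Fix a bounded open set $U$ and a smooth metric $H$ very close to $g_0$ in measure on $U_1$. By Lemma \ref{lem:steady}(ii) and \eqref{eq:slice} with $\lambda=\frac14$, for small $t$ each of the inequalities $\delta(G_t,H)\le\frac14$ and $\delta(G_t',H)\le\frac14$ holds on more than half of $U$. At a common point, $\delta(G_t,G_t')\le\frac12$.
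\end{proof}

\section{A priori energy estimates}\label{sec:energy}

Fix a smooth non-decreasing function $\chi$ with $\chi(r)=r$ for $r\le\frac18$ and $\chi$ constant for $r\ge\frac14$. The truncated energy density is
\[
F(g,H)=\chi\big(|g-H|_H^2\big).
\]
It satisfies $C^{-1}\hd(g,H)^2\le F(g,H)\le C\hd(g,H)^2$.

\begin{lemma}\label{lem:energy}
There is $c_0=c_0(n)\in(0,1)$ with the following property. Let $g$ be a solution, $H$ a locally Lipschitz metric independent of time, and $\zeta\ge0$ Lipschitz with compact support. Put $F=F(g(s),H)$ and
\[
J(s)=\int\Big(F\,|D\zeta|_H^2+\big(|DH|_H^2+|\cR|_g\big)\zeta^2\Big).
\]
Then
\begin{align}
\frac d{ds}\int F\zeta^2+\int|Dg|_g^2\zeta^2&\le C\int_{\{\delta(g,H)>c_0\}}|Dg|_g^2\zeta^2+CJ(s),\label{eq:forward}\\
\Big|\frac d{ds}\int F\zeta^2\Big|&\le C\int|Dg|_g^2\zeta^2+CJ(s).\label{eq:twosided}
\end{align}
\end{lemma}

\begin{proof}
Denote partial derivatives of $F$ in its two arguments by subscripts. As $F$ is invariant under changes of frame, $D_a(F_g)=F_{gg}D_ag+F_{gH}D_aH$. Inserting \eqref{eq:div} and integrating by parts, we find
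\begin{align*}
\frac d{ds}\int F\zeta^2=&-\int g^{ab}F_{gg}[D_ag,D_bg]\,\zeta^2-\int g^{ab}F_{gH}[D_bg,D_aH]\,\zeta^2\\
&-2\int g^{ab}F_g[D_bg]\,\zeta D_a\zeta+\int F_g[Q(g)]\,\zeta^2 .
\end{align*}
All integrands vanish unless $|g-H|_H<\frac12$. On that set the norms of $g$ and $H$ are comparable, $|F_g|\le C\sqrt F$, and $|F_{gg}|+|F_{gH}|\le C$. By \eqref{eq:Q}, the last three integrands are bounded by
\begin{equation}\label{eq:errors}
C\Big(|Dg|\,|DH|\,\zeta^2+\sqrt F\,|Dg|\,\zeta|D\zeta|+\sqrt F\,|Dg|^2\zeta^2+|\cR|\,\zeta^2\Big).
\end{equation}
Young's inequality gives \eqref{eq:twosided}.

Where $\delta(g,H)\le c_0$ and $c_0$ is small, we have $F=|g-H|_H^2\le Cc_0^2$ and
\[
g^{ab}F_{gg}[D_ag,D_bg]=2g^{ab}\langle D_ag,D_bg\rangle_H\ge2(1-Cc_0)|Dg|_g^2 .
\]
There \eqref{eq:errors} is at most $\frac12|Dg|_g^2\zeta^2$ plus $C$ times the integrand of $J$. On the complement we use the bounds that gave \eqref{eq:twosided}. This proves \eqref{eq:forward}.
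\end{proof}

On $\BBR^n$ we will also integrate by parts against the weights $\zeta_{t,x}$, always on time intervals on which $|Dg|_g$ is bounded. This is justified by using $(\zeta_{t,x}-\theta)^+$, which has compact support by completeness, and letting $\theta\to0$.

\begin{lemma}\label{lem:interior}
There is $\eta_0=\eta_0(n)\in(0,c_0/2]$ with the following property. Let $G$ be a normalized $\eps$-slow family, and let $g,g'$ be solutions on $(0,T]$ with $\delta(g(t),G_t)\le\eta$ and $\delta(g'(t),G_t)\le\eta$ everywhere, where $\eta\le\eta_0$. Then
\begin{gather}
\sqrt t\,|Dg|_g+t\,|D^2g|_g+t\,|\partial_tg|_g\le C(\eps+\eta),\label{eq:grad}\\
\delta(g(t),G_t)(x)^2\le C\eps^2+C\fint_{t/2}^t\fint_{B_t(x)}F(g(s),G_t)\,dy\,ds,\label{eq:sup1}\\
\delta(g(t),g'(t))(x)^2\le C\fint_{t/2}^t\fint_{B_t(x)}|g-g'|_g^2\,dy\,ds .\label{eq:sup2}
\end{gather}
In the chart of Lemma \ref{lem:geometry}(b), all derivatives of $t^{-1}\Psi^*g(ts)$ at $(s,y)=(1,0)$ are bounded in terms of their order and $(M,h)$.
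\end{lemma}

\begin{proof}
Estimates of this type are standard, see \cite{Si02,KL12}. We include the argument. Put $\tilde g(s)=t^{-1}\Psi^*g(ts)$, $v=\tilde g-I$ and $\theta=\eps+\eta$. On $Z=[\frac12,1]\times\BB_2$ we have $|v|\le C\theta$ and
\[
\partial_sv-\tilde g^{ab}\partial_a\partial_bv=P(\tilde g,\tilde g^{-1},\partial v,\Gamma,\partial\Gamma).
\]
Here $P$ is a polynomial that is homogeneous of weight two, if $\partial v$ and $\Gamma$ have weight one and $\partial\Gamma$ has weight two. Thus $|P|\le C(|\partial v|^2+\eps^2)$.

Let $q=n+3$. Let $\xi$ be a cut-off that vanishes near the parabolic boundary of $Z$ and equals $1$ on $[\frac58,1]\times\BB_1$. Set $Y=\|\xi\,\partial v\|_{L^{2q}}$ and $N=\|\xi^2\partial^2v\|_{L^q}$. Integration by parts in space and H\"older's inequality give
\[
Y^{2q}\le C\theta\big(Y^{2q-2}N+Y^{2q-1}\big),\qquad\text{hence}\qquad Y^2\le C\theta(N+\theta).
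\]
Applying (P1) to $\xi^2v$, we get $N\le C(\theta N+Y^2+Y+\theta)$. For small $\theta$ it follows that $N+Y\le C\theta$. By (P1) again, $\partial v$ has H\"older norm at most $C\theta$ where $\xi=1$. The Schauder estimates now bound $\partial^2v$ and $\partial_sv$ by $C\theta$ on $Z'=[\frac34,1]\times\BB_{1/2}$, and they bound all higher derivatives. This proves \eqref{eq:grad} and the last assertion.

On $Z'$, the functions $v$ and $w=\tilde g-\tilde g'$ therefore satisfy
\[
|\partial_sv-\tilde g^{ab}\partial_a\partial_bv|\le C(|\partial v|+\eps^2),\qquad
|\partial_sw-\tilde g^{ab}\partial_a\partial_bw|\le C(|\partial w|+|w|).
\]
Hence (P2) applies to $|v|^2+\eps^4$ and to $|w|^2$. Since $\Psi(\BB_{1/2})\subseteq B_t(x)$ and $\delta(\hat G,I)\le C\eps$, we obtain \eqref{eq:sup1} and \eqref{eq:sup2}.
\end{proof}

Let $G$ be a normalized gauge for $g_0$ on $(0,T]$. We call a solution $g$ on $(0,T]$ \emph{$G$-admissible} if it has trace $g_0$ and $\delta(g(t),G_t)\le\eta_0$ everywhere. No integrability of $Dg$ near $t=0$ is assumed. The following proposition is the central estimate of the paper.

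\begin{proposition}\label{prop:carleson}
Let $G$ be a normalized $\eps$-gauge for $g_0$, let $g$ be $G$-admissible, and put $d\mu=|Dg|_g^2\,dy\,ds$. There is $C_1=C_1(n)$ such that
\[
\sup\delta(g(t),G_t)\le C_1\eps,\qquad\|\mu\|_{\mathcal C}\le C_1\eps^2 .
\]
Moreover, $g$ is a complete $C\eps$-Carleson solution and $|\Rm(g(t))|_{g(t)}\le C\eps/t$.
\end{proposition}

\begin{proof}
For $\sigma>0$ let $\mu_\sigma$ be the restriction of $\mu$ to times $s>\sigma$. By \eqref{eq:grad}, $\|\mu_\sigma\|_{\mathcal C}<\infty$. Fix $t\in(\sigma,T]$ and $x\in M$. We use Lemma \ref{lem:energy} with $H=G_t$ and $\zeta=\zeta_{t,x}$.

\textbf{Step 1.} The exceptional set. Let
\[
E=\{(s,y)\mid s\le t,\ \delta(g(s),G_t)(y)>c_0\}.
\]
On $E$ we have $\delta(G_s,G_t)>c_0/2$. Apply Lemma \ref{lem:weak} with $\lambda=c_0/2$ and $U=B_t(y)$, as Lemma \ref{lem:steady}(i) permits. Together with \eqref{eq:G2} and Chebyshev's inequality, it gives
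\[
\mu_\sigma\big(E\cap((0,t]\times B_t(y))\big)\le C\|\mu_\sigma\|_{\mathcal C}\,\big|\{z\in B_t(y,2)\mid\delta(g_0,G_t)>c_0/4\}\big|\le C\eps^2\|\mu_\sigma\|_{\mathcal C}|B_t(y)| .
\]
By Lemma \ref{lem:geometry}(d), $\int_E\zeta^2d\mu_\sigma\le C\eps^2\|\mu_\sigma\|_{\mathcal C}|B_t(x)|$.

\textbf{Step 2.} Absorption. We have $|D\zeta|_H^2\le\kappa^2\zeta^2/t$ and $|DH|_H^2\le\eps^2/t$. With \eqref{eq:R} and Gr\"onwall's inequality, \eqref{eq:forward} yields
\begin{equation}\label{eq:key}
\sup_{\sigma\le s\le t}\int F(g(s),G_t)\zeta^2+\int_\sigma^t\!\!\int|Dg|_g^2\zeta^2\le C\int F(g(\sigma),G_t)\zeta^2+C\eps^2\big(1+\|\mu_\sigma\|_{\mathcal C}\big)|B_t(x)| .
\end{equation}
The function $F$ is bounded, and $\zeta\ge e^{-\kappa}$ on $B_t(x)$. Taking the supremum over $t$ and $x$, we get $\|\mu_\sigma\|_{\mathcal C}\le C+C\eps^2\|\mu_\sigma\|_{\mathcal C}$. Hence $\|\mu_\sigma\|_{\mathcal C}\le C$, uniformly in $\sigma$.

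\textbf{Step 3.} Conclusion. Insert this bound into \eqref{eq:key} and let $\sigma\to0$. By dominated convergence, the first integral on the right tends to $\int F(g_0,G_t)\zeta^2$. This is at most $C\eps^2|B_t(x)|$ by \eqref{eq:G2} and Lemma \ref{lem:geometry}(d). Thus
\[
\sup_{0<s\le t}\fint_{B_t(x)}F(g(s),G_t)+\int_0^t\fint_{B_t(x)}|Dg|_g^2\le C\eps^2 .
\]
This bounds $\|\mu\|_{\mathcal C}$, and \eqref{eq:sup1} bounds $\delta(g(t),G_t)$.

Now \eqref{eq:grad} holds with $\eta=C_1\eps$, and $B_{g(t)}(x,\sqrt t)$ lies between $B_t(x,\frac12)$ and $B_t(x,2)$. So $g$ is a complete $C\eps$-Carleson solution. Finally, $|\Rm(g)|_g\le C(|D^2g|_g+|Dg|_g^2+|\cR|_g)\le C\eps/t$.
\end{proof}

\section{Traces of Carleson solutions}\label{sec:traces}

If $g$ is an $\eps$-Carleson solution, then $G_t=g(t)$ is an $\eps$-slow family. It is normalized on $\BBR^n$, and on a closed manifold it is normalized after decreasing $T$.

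\begin{proposition}\label{prop:trace}
Let $g$ be an $\eps$-Carleson solution such that $G_t=g(t)$ is normalized on $(0,T]$. Then $g$ has a trace $g_0$, and $G$ is a $C\eps$-gauge for $g_0$.
\end{proposition}

\begin{proof}
Apply \eqref{eq:twosided} with $H=g(t)$ and $\zeta=\zeta_{T,x}$, and integrate from $s$ to $t$. We have $F(g(t),H)=0$ and $|D\zeta|_H^2\le C(T/t)^\eps\zeta^2/T$. For $s\le t$ this gives
\[
\int F(g(s),g(t))\zeta^2\le C\int_0^t\!\!\int\big(|Dg|_g^2+|\cR|_g\big)\zeta^2+Ct\int|Dg(t)|_{g(t)}^2\zeta^2+C(t/T)^{1-\eps}\int\zeta^2 .
\]
By the Carleson condition, \eqref{eq:R} and Lemma \ref{lem:geometry}(d), the first integral is finite for $t=T$. Hence the first and third terms tend to zero with $t$, and the second tends to zero along some sequence $t_k\to0$. So $g(s)$ is Cauchy in measure on bounded sets as $s\to0$. Let $g_0$ be its limit.

Next apply \eqref{eq:twosided} with $H=g(t)$ and $\zeta=\zeta_{t,x}$. Gr\"onwall's inequality, run backwards from time $t$, gives for all $s\le t$
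\[
\int F(g(s),g(t))\zeta^2\le C\int_0^t\!\!\int\big(|Dg|_g^2+|\cR|_g+\eps^2/t\big)\zeta^2\le C\eps^2|B_t(x)| .
\]
Letting $s\to0$ proves \eqref{eq:G2} with $C\eps$ in place of $\eps$.
\end{proof}

Along a sequence of solutions, the quadratic term in \eqref{eq:div} could in principle concentrate at $t=0$ and change the trace of the limit. The next lemma excludes this.

\begin{lemma}\label{lem:attain}
Let $G$ be a normalized $\eps$-gauge for $g_0$ and let $g$ be $G$-admissible. Let $U$ be bounded, $H$ a smooth metric, and $\delta(G_T,h)\le\Lambda$ on $U_1$. There are $t_0,C'>0$, depending only on $h,H,U,\eps,T,\Lambda$, such that
\[
\omega_U(g(t),H)^2\le C\,\omega_{U_2}(g_0,H)^2+C'\sqrt t\qquad\text{for }t\le t_0 .
\]
\end{lemma}

\begin{proof}
Take $t_0\le1$ from Lemma \ref{lem:steady}(ii), applied to $U_1$. Use \eqref{eq:forward} with $\zeta=(1-\dist_h(\cdot,U))^+$. Then $\int_0^tJ\le C'\sqrt t$, because $|\cR|_{g(s)}\le C(h)s^{-1/2}$. Where $\delta(g(s),H)>c_0$ we have $\delta(G_s,H)>c_0/2$. By Lemma \ref{lem:weak} and Proposition \ref{prop:carleson}, the time integral of the first term on the right of \eqref{eq:forward} is at most
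\[
C\,\big|\{z\in U_2\mid\delta(g_0,H)>c_0/4\}\big|\le C\,\omega_{U_2}(g_0,H)^2 .
\]
Integrate \eqref{eq:forward} from $\sigma$ to $t$ and let $\sigma\to0$.
\end{proof}

\section{Existence of solutions for rough initial data}\label{sec:existence}

\subsection{Regular data and compactness}

\begin{lemma}\label{lem:smooth}
Let $g_0$ be regular, and let $G$ be a normalized $\eps$-gauge for $g_0$ on $(0,T]$ with $\delta(G_T,h)$ bounded. Then the regular solution with initial value $g_0$ exists on $[0,T]$ and is $G$-admissible.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:steady}(ii), $g_0$ is steady on $(0,t_0]\times M$ for some $t_0>0$. With \eqref{eq:G2} this gives $\delta(g_0,G_t)\le3\eps$ for $t\le t_0$. Hence $S(t)=\sup_M\delta(g(t),G_t)$ is less than $\eta_0$ for small $t$.

The function $S$ is continuous as long as the regular solution exists. If $S\le\eta_0$ on $(0,T']$, then Proposition \ref{prop:carleson} gives $S\le C_1\eps<\eta_0$ there. Therefore $S\le C_1\eps$ throughout. By Lemma \ref{lem:interior}, the bounds in (P3) persist up to time $T$.
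\end{proof}

\begin{lemma}\label{lem:compact}
Let $g_0^j\to g_0$ locally in measure. Let $G^j$ be normalized $\eps$-gauges for $g_0^j$ on $(0,T]$, with $\delta(G_T^j,h)$ bounded on bounded sets uniformly in $j$. Let $g^j$ be $G^j$-admissible. Then, along a subsequence, $G^j\to G$ locally uniformly and $g^j\to g$ in $C^\infty_{loc}((0,T]\times M)$. The limit $G$ is a normalized $C\eps$-gauge for $g_0$, and $g$ is $G$-admissible.
\end{lemma}

\begin{proof}
Convergent subsequences exist by \eqref{eq:G1}, Lemma \ref{lem:interior} and the Arzel\`a--Ascoli theorem. Conditions \eqref{eq:G1} and \eqref{eq:G0}, the equation, and the bound $\delta(g^j,G^j)\le\eta_0$ pass to the limit. Every point of $B_t(x)$ lies in $B_t^j(x)$ for large $j$, and $B_t^j(x)\subseteq B_t(x,2)$ for large $j$. Fatou's lemma gives
\[
\int_{B_t(x)}\hd(g_0,G_t)^2\le\eps^2|B_t(x,2)|\le C\eps^2|B_t(x)| .
\]

The constants in Lemma \ref{lem:attain} do not depend on $j$, so its estimate holds for $g$ and $g_0$. For bounded $U$ and smooth $H$ we conclude that
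\[
\limsup_{t\to0}\omega_U(g(t),g_0)\le C\,\omega_{U_2}(g_0,H).
\]
The right side can be made arbitrarily small. So $g$ has trace $g_0$.
\end{proof}

\subsection{Measurable data}

\begin{proposition}\label{prop:closed}
Let $M$ be closed and let $G$ be a normalized $\eps$-gauge for $g_0$ on $(0,T]$. Then there is a $G$-admissible solution.
\end{proposition}

\begin{proof}
Choose smooth metrics $H^j\to g_0$ in measure. Choose $\tau_j\to0$ such that $H^j$ is steady on $(0,\tau_j]\times M$. By \eqref{eq:slice},
\[
|\{\delta(G_{\tau_j},H^j)>10\eps\}|\le C\,|\{\delta(g_0,H^j)>5\eps\}|\to0 .
\]
Let $\theta_j\colon M\to[0,1]$ be continuous, equal to $1$ where $\delta(G_{\tau_j},H^j)\le10\eps$ and to $0$ where $\delta(G_{\tau_j},H^j)\ge11\eps$. The continuous metrics $\theta_jH^j+(1-\theta_j)G_{\tau_j}$ lie within $11\eps$ of $G_{\tau_j}$ and converge to $g_0$ in measure. Approximating them uniformly, we obtain smooth metrics $g_0^j\to g_0$ in measure with $\delta(g_0^j,G_{\tau_j})\le12\eps$.

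We claim that $G_t^j=G_{\max\{t,\tau_j\}}$ is a normalized $C\eps$-gauge for $g_0^j$. Conditions \eqref{eq:G1} and \eqref{eq:G0} are inherited from $G$, and \eqref{eq:G2} is clear for $t\le\tau_j$. For $t>\tau_j$ we use
\[
\hd(g_0^j,G_t)\le12\eps+\hd(G_{\tau_j},g_0)+\hd(g_0,G_t).
\]
The mean square of the middle term on $B_t(x)$ is at most $C\eps^2$, by \eqref{eq:G2} at time $\tau_j$ and Lemma \ref{lem:geometry}(d) with $s=\tau_j$. This proves the claim.

Lemma \ref{lem:smooth} now provides $G^j$-admissible solutions on $(0,T]$. Since $G^j\to G$, Lemma \ref{lem:compact} finishes the proof.
\end{proof}

\begin{proposition}\label{prop:euclid}
Let $M=\BBR^n$ and let $g_0$ be as in Theorem \ref{thm:main}(i). Then $g_0$ has a $C(n,K)\beta$-gauge $G$ on $(0,\infty)$, and there is a solution that is $G$-admissible on every interval $(0,T]$.
\end{proposition}

\begin{proof}
Truncate $u$ at the levels $\pm j$. Then mollify the truncation and $\gamma$ at scale $1/j$ to obtain $u_j$ and $\gamma_j$. Neither operation increases $[\,\cdot\,]_\infty$. Moreover $K^{-1}h\le\gamma_j\le Kh$ and $u_j\to u$ in $L^1_{loc}$. The metrics $g_0^j=e^{2u_j}\gamma_j$ are regular and converge to $g_0$ locally in measure.

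Lemma \ref{lem:construct} provides $C(n,K)\beta$-gauges $G^j$ on $(0,\infty)$. For each $T$, the function $\delta(G_T^j,h)$ is bounded for fixed $j$, and it is bounded on bounded sets uniformly in $j$. Apply Lemmas \ref{lem:smooth} and \ref{lem:compact} for $T=1,2,\dots$ and take a diagonal subsequence.
\end{proof}

\section{Uniqueness results and Carleson measure well-posedness}\label{sec:uniqueness}

\subsection{Uniqueness of admissible solutions}
The pointwise bound $|Dg|_g^2\le C\eps^2/t$ is not integrable in time, so a direct Gr\"onwall argument fails. The Carleson estimate takes its place.

\begin{proposition}\label{prop:unique}
Let $G$ be a normalized $\eps$-gauge for both $g_0$ and $g_0'$. Let $g,g'$ be $G$-admissible solutions with these traces. Then
\[
\sup\delta(g(t),g'(t))\le C\,\|\hd(g_0,g_0')\|_{L^\infty}.
\]
In particular, $g=g'$ if $g_0=g_0'$.
\end{proposition}

\begin{proof}
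Put $w=g-g'$, $\Theta=\sup\delta(g,g')$ and $\Theta_0=\|\hd(g_0,g_0')\|_{L^\infty}$. By Proposition \ref{prop:carleson}, $\Theta\le2C_1\eps$. In this proof all norms are taken with respect to $g$, and $p=|Dg|+|Dg'|$. From \eqref{eq:div} we obtain
\[
\partial_sw=D_a(g^{ab}D_bw)+D_a\big((g^{ab}-g'^{ab})D_bg'\big)+Q(g)-Q(g'),
\]
where
\[
|g^{-1}-g'^{-1}|\le C|w|,\qquad|Q(g)-Q(g')|\le C\big(p|Dw|+(p^2+|\cR|)|w|\big).
\]

Fix $t,x$, and let $\zeta=\zeta_{t,x}$ and $e(s)=\int|w(s)|^2\zeta^2$. The derivative of $|w|^2$ is $2\langle w,\partial_sw\rangle$ plus a contraction of $\partial_sg$, $w$ and $w$. We insert the equations for $w$ and $g$ and integrate the divergence terms by parts. A derivative that falls on the metric in a contraction produces a factor of at most $Cp$. Hence
\[
e'+2\int|Dw|^2\zeta^2\le C\int\Big(p|w||Dw|+(p^2+|\cR|)|w|^2\Big)\zeta^2+C\int\big(|Dw|+p|w|\big)|w|\,\zeta|D\zeta| .
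\]
For $s\le t$ we have $|D\zeta|^2\le C(t/s)^\eps\zeta^2/t$. Young's inequality and $|w|\le C\Theta$ give
\[
e'(s)\le C\Theta^2\int(p^2+|\cR|)\zeta^2+\frac Ct\Big(\frac ts\Big)^\eps e(s).
\]

The coefficient of $e(s)$ has integral at most $C$ over $(0,t)$. By Proposition \ref{prop:carleson}, \eqref{eq:R} and Lemma \ref{lem:geometry}(d), the first term has integral at most $C\Theta^2\eps^2|B_t(x)|$. By dominated convergence, $\limsup_{\sigma\to0}e(\sigma)\le C\Theta_0^2|B_t(x)|$. Gr\"onwall's inequality therefore yields
\[
\sup_{s\le t}e(s)\le C\big(\Theta_0^2+\eps^2\Theta^2\big)|B_t(x)| .
\]
Now \eqref{eq:sup2} implies $\Theta^2\le C\Theta_0^2+C\eps^2\Theta^2$, and the last term can be absorbed.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:char}]
Part (i) is Proposition \ref{prop:trace}. For (ii), restrict the gauge to an interval on which it is normalized and apply Propositions \ref{prop:closed} and \ref{prop:carleson}.

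For (iii), let $g,g'$ be $\eps_0$-Carleson solutions with trace $g_0$. By Proposition \ref{prop:trace}, both are normalized $C\eps_0$-gauges for $g_0$ on some interval $(0,T']$. By Lemma \ref{lem:gaugeunique}, $\delta(g,g')\le C\eps_0\le\eta_0$ there. Thus both solutions are admissible for the gauge $G=g$, and Proposition \ref{prop:unique} gives $g=g'$ on $(0,T']$. For later times we use the uniqueness in (P3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
On a closed manifold, combine Lemma \ref{lem:construct} with Theorem \ref{thm:char}. On $\BBR^n$, existence and the estimates follow from Propositions \ref{prop:euclid} and \ref{prop:carleson}. The proof of Theorem \ref{thm:char}(iii) applies on $\BBR^n$ as well, and it covers every common interval at once because all slow families are normalized.
\end{proof}

\section{Lower bounds for the scalar curvature}\label{sec:scal}

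\begin{theorem}\label{thm:scalgauge}
Let $M$ be closed. Let $g_0^j$ be smooth metrics with $\Scal(g_0^j)\ge k$ that converge in measure to a measurable metric $g_0$. Suppose that they have $\eps$-gauges $G^j$ on a common interval $(0,T]$, with $\delta(G_T^j,h)$ uniformly bounded and $\eps\le\eps(n)$. Then $g_0$ is the trace of a $C\eps$-Carleson solution with $\Scal(g(t))\ge k$ for all $t$. If $g_0$ is smooth, then $\Scal(g_0)\ge k$.
\end{theorem}

\begin{proof}
After decreasing $T$ independently of $j$, all gauges are normalized. By Lemma \ref{lem:smooth}, the regular solutions $g^j$ exist on $[0,T]$ and are $G^j$-admissible. Along \eqref{eq:flow} we have
\[
\partial_t\Scal=\Delta_g\Scal+X(\Scal)+2|\Ric|^2,
\]
so the maximum principle gives $\Scal(g^j(t))\ge k$. By Lemma \ref{lem:compact}, a subsequence converges smoothly for $t>0$ to a $G$-admissible solution $g$, where $G$ is a $C\eps$-gauge for $g_0$. Hence $\Scal(g(t))\ge k$, and $g$ is a $C\eps$-Carleson solution by Proposition \ref{prop:carleson}.

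If $g_0$ is smooth, its regular solution is also $G$-admissible by Lemma \ref{lem:smooth}. By Proposition \ref{prop:unique} it equals $g$. So $g$ is smooth up to $t=0$, and we may let $t\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:scal}]
We have $2|u_j|\le\delta(g_0^j,h)+\log K$, so the functions $u_j$ are bounded in measure. Their mean oscillation is at most $\beta$ on each ball of a fixed finite cover of $M$. Their means on these balls are therefore bounded, and so is $\|u_j\|_{L^1}$. Lemma \ref{lem:construct} now provides gauges to which Theorem \ref{thm:scalgauge} applies.
\end{proof}

\section{Appendix}

\subsection{Gauges for metrics of bounded eccentricity}

\begin{lemma}\label{lem:construct}
Let $g_0=e^{2u}\gamma$ satisfy the hypotheses of Theorem \ref{thm:main}, with $\beta\le\beta_0(n,K)$. Then $g_0$ has a $C(n,K)\beta$-gauge $G$ with the following properties.
\begin{enumerate}[label=\upshape(\roman*)]
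\item If $M=\BBR^n$, it is defined on $(0,\infty)$, and $\delta(G_t,h)(x)$ is bounded in terms of $n,K,t$ and $\int_{B_h(x,1)}|u|$.
\item If $M$ is closed, it is defined on an interval $(0,T]$. Both $T$ and a bound for $\delta(G_T,h)$ depend only on $h,K,\beta,r$ and an upper bound for $\|u\|_{L^1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof $C$ may also depend on $K$. Fix a smooth function $\psi\ge0$ on $[0,\infty)$ that is positive near $0$ and supported in $[0,1)$. For a scalar or matrix-valued function $f$, put
\[
f_\rho(x)=\frac{\int\psi(\dist_h(x,y)^2/\rho^2)f(y)\,dy}{\int\psi(\dist_h(x,y)^2/\rho^2)\,dy}.
\]
On $\BBR^n$ we allow all $\rho>0$. On a closed manifold we allow $\rho\le r_1$, where $r_1=r_1(h,K,\beta,r)$ is small. Since $f_\rho$ reproduces constants,
\begin{equation}\label{eq:moll}
\rho|\partial_xf_\rho|+\rho|\partial_\rho f_\rho|\le C[f]_\rho .
\end{equation}
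We restrict the matrix $\gamma_\rho(x)$ to $T_xM$. This adds a term of size at most $C(h)K$ to its covariant derivative, which is at most $\beta/\rho$ if $r_1$ is small. Thus
\[
(2K)^{-1}h\le\gamma_\rho\le2Kh,\qquad\rho|D\gamma_\rho|_h+\rho|\partial_\rho\gamma_\rho|_h\le C\beta .
\]

By \eqref{eq:moll}, the derivative of $\log\rho+u_\rho(x)$ with respect to $\log\rho$ lies in $[\frac12,\frac32]$. So the equation
\[
\log\rho+u_\rho(x)=\tfrac12\log t
\]
determines a smooth function $\rho=\rho(t,x)$. On $\BBR^n$ it is defined for all $t>0$, and $|\log\rho|\le2|\frac12\log t-u_1(x)|$. On a closed manifold it is defined for $t\le T$, if $\frac12\log T\le\log r_1-\sup|u_{r_1}|$. The same comparison, with $r_1$ in place of $1$, bounds $|\log\rho(T,x)|$. Define
\[
G_t=e^{2u_\rho}\gamma_\rho=t\rho^{-2}\gamma_\rho,\qquad\rho=\rho(t,x).
\]
The bounds for $\delta(G_t,h)$ in (i) and (ii) follow from those for $\log\rho$.

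Implicit differentiation gives $|2t\,\partial_t\rho/\rho-1|\le C\beta$ and $|D\rho|_h\le C\beta$. Differentiating $G_t=t\rho^{-2}\gamma_\rho$, we obtain
\[
t|\partial_tG_t|_{G_t}+\sqrt t\,|DG_t|_{G_t}\le C\beta .
\]
This is \eqref{eq:G1}.

Fix $(t,x)$, and put $\rho=\rho(t,x)$ and $L=\sqrt{8K}$. For small $\beta$ we have $\rho/2\le\rho(t,y)\le2\rho$ on $B_h(x,L\rho)$. There $L^{-2}\rho^{-2}h\le G_t/t\le L^2\rho^{-2}h$, and hence
\[
B_h(x,\rho/L)\subseteq B_t(x)\subseteq B_h(x,L\rho).
\]
Let $B^*=B_h(x,(L+2)\rho)$. On a closed manifold its radius is at most $r$ if $r_1$ is small. For $f\in\{u,\gamma\}$ and $y\in B_t(x)$, the value $f_{\rho(t,y)}(y)$ differs from the mean of $f$ on $B^*$ by at most $C\beta$. Finally,
\[
\delta(g_0,G_t)(y)\le2|u(y)-u_{\rho(t,y)}(y)|+2K|\gamma(y)-\gamma_{\rho(t,y)}(y)| .
\]
Since $|B^*|\le C|B_t(x)|$, the mean square of the right side on $B_t(x)$ is at most $C\beta^2$. This is \eqref{eq:G2}.
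\end{proof}

\subsection{An example of unbounded eccentricity}
Let $M=N\times S^1$ with $N$ closed and $h=h_N+dz^2$. Let $g_0=h_N+e^{2u}dz^2$, where $u$ is a function on $N$ with $[u]_r\le\beta$ small. For small $t$ put
\[
G_t=h_N+e^{2u_{\sqrt t}}dz^2 .
\]
Then $\delta(G_s,G_t)=2|u_{\sqrt s}-u_{\sqrt t}|$ and $|DG_t|_{G_t}=2|du_{\sqrt t}|_{h_N}$. So \eqref{eq:moll} gives \eqref{eq:G1} with $\eps=C\beta$.

The ball $B_t(y,z)$ occupies a fixed fraction of the product of $B_{h_N}(y,\sqrt t)$ with an interval, and it is contained in that product. The function $\delta(g_0,G_t)=2|u-u_{\sqrt t}|$ does not depend on $z$, so \eqref{eq:G2} follows as well. Theorem \ref{thm:char} thus applies, for instance, to $u=a\log\dist_{h_N}(\cdot,y_0)$ with small $a>0$. For this metric the circle $\{y_0\}\times S^1$ has length zero.

\end{document}
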